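\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{Z}_{\ge0}}
\newcommand{\Rp}{\mathbb{R}_{\ge0}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Equality in the Demailly--Pham inequality]
{Minimal $L^2$ integrals and the equality case of the Demailly--Pham inequality}
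\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this article, we determine the plurisubharmonic germs that attain the Demailly--Pham lower bound for the log canonical threshold, in every dimension and codimension: in suitable holomorphic coordinates, they have the multiplier ideals of $\max_j d_j\log|\zeta_j|$. We also refine the inequality and prove that it is stable at an optimal linear rate. The proofs use an optimal jets $L^2$ extension along a flag, derived from the concavity of minimal $L^2$ integrals. As applications, we prove Bivi\`a-Ausina's conjecture on ideals with minimal log canonical threshold, and we characterize monomial valuations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi\not\equiv-\infty$ be a plurisubharmonic germ at the origin $o\in\C^n$, and let $(\cO,\fm)$ be the local ring of holomorphic germs at $o$. Recall that the multiplier ideal $\cJ(\varphi)$ consists of the $F\in\cO$ for which $|F|^2e^{-2\varphi}$ is integrable near $o$. The jumping numbers and the log canonical threshold of $\varphi$ are
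\[
c^F(\varphi):=\sup\{\lambda\ge0:F\in\cJ(\lambda\varphi)\}\quad(F\ne0),\qquad c(\varphi):=c^1(\varphi)
\]
(see \cite{DK,Laz,JM14}). Let $e_k(\varphi)$ be the Lelong number of $(dd^c\varphi)^k$ at $o$, where $(dd^c\log|z|)^n=\delta_o$, and let $e_0(\varphi):=1$. For an ideal $\fa=(g_1,\ldots,g_r)$, put $|\fa|:=(\sum|g_i|^2)^{1/2}$. The invariants of $\fa$ are by definition those of $\log|\fa|$.

Skoda \cite{Sk} proved that $1/e_1\le c\le n/e_1$. For $\fm$-primary ideals, de Fernex--Ein--Musta\c{t}\u{a} \cite{dFEM} obtained $c\ge n/e_n^{1/n}$, and this was extended to plurisubharmonic functions in \cite{D09,ACKPZ}. Demailly--Pham \cite{DP} strengthened both lower bounds to
\begin{equation}\label{eq:DP}
c(\varphi)\ge\sum_{k=1}^{l}\frac{e_{k-1}(\varphi)}{e_k(\varphi)}
\end{equation}
with $l=n$. Versions for singularities of codimension $l<n$ are due to Rashkovskii \cite{Ra} and Baily \cite{Ba}.

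Both sides of \eqref{eq:DP} agree for $\max_{j\le l}d_j\log|z_j|$, and both are invariant under changes of coordinates. This leads to the following problem and conjecture.

\begin{Problem}[see \cite{Ra}]\label{prob}
Which plurisubharmonic germs give equality in \eqref{eq:DP}?
\end{Problem}

\begin{Conjecture}[Bivi\`a-Ausina \cite{BA}, see also \cite{Ba}]\label{conj}
If an $\fm$-primary ideal $\fa$ gives equality in \eqref{eq:DP} with $l=n$, then $\fa$ has the integral closure of $(\zeta_1^{d_1},\ldots,\zeta_n^{d_n})$ for some holomorphic coordinates $\zeta$ and positive integers $d_j$.
\end{Conjecture}

For $l=1$, Guan--Zhou \cite{GZ2} answered Problem \ref{prob}. When all the ratios $e_k/e_{k-1}$ coincide, the extremal ideals were found in \cite{dFEM} and the extremal functions in \cite{Ra}. Bivi\`a-Ausina \cite{BA} treated the ideals whose threshold is given by their Newton polyhedron in the chosen coordinates. Recently, Baily \cite{Ba} proved Conjecture \ref{conj} for homogeneous ideals. He also reduced the local case to a conjecture on valuations, which he verified in codimension one and in dimension two.

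In this article, we answer Problem \ref{prob} for all $n$ and $l$, and we prove Conjecture \ref{conj}.

The method has a parallel in the work of Bao--Guan--Mi--Yuan \cite{BGMY} on the concavity of minimal $L^2$ integrals degenerating to linearity. They extend jets from a fibre with an optimal estimate, for a weight that is the sum of a pole along the fibre and a plurisubharmonic function on the total space. Rigidity appears when this estimate meets an opposite one. We iterate such an extension along a flag, and obtain a concave function $\Theta$ that bounds the jumping numbers from below. Equality in \eqref{eq:DP} forces $\Theta$ to be linear, and the extensions of the jets $z_1,\ldots,z_n$ then provide the coordinates. Passing to initial monomials is the idea of \cite{dFEM,DP}, and $\Theta$ describes the Newton--Okounkov region of \cite{Mu,KK}. Initial monomials were combined with $L^2$ extension by Hiep \cite{Hi}.

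We now fix the setting. Let $1\le l\le n$. We assume that $e_1(\varphi)>0$ and that one of the following holds:

(a) $l=1$;

(b) $\varphi$ is locally bounded outside an analytic germ of codimension at least $l$;

(c) $l=n$, and $\varphi$ lies in Cegrell's class \cite{Ce} near $o$, up to an additive constant.

Then $e_1,\ldots,e_l$ are defined, and $0<c^F(\varphi)<+\infty$ for every $F\neq0$. Let $0<d_1\le\cdots\le d_l$ be real numbers such that
\begin{equation}\label{eq:hyp}
e_k(\varphi)\le d_1\cdots d_k\qquad(1\le k\le l),
\end{equation}
and put
\[
b:=(1/d_1,\ldots,1/d_l,0,\ldots,0)\in\Rp^n,\qquad D:=1/d_1+\cdots+1/d_l.
\]
The sequence $e_k$ is logarithmically convex (see \cite{DP,Ra}), so one may take $d_k=e_k/e_{k-1}$. For this choice, $D$ is the right-hand side of \eqref{eq:DP}.

For $x\in\Rp^n$ we write $|x|:=\sum x_j$, and inequalities between vectors are componentwise. The unit vectors are $\bu_1,\ldots,\bu_n$, and $\one:=\sum\bu_j$. Coordinates are always holomorphic and centred at $o$. For coordinates $\zeta$ and $w\in\Rp^n\setminus\{0\}$, let
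\[
\Phi_{\zeta,w}:=\max_{j:\,w_j>0}\frac1{w_j}\log|\zeta_j|.
\]

\subsection{Main results}

\subsubsection{A refinement of the inequality}
The jumping numbers of the coordinate functions can be inserted between the two sides of \eqref{eq:DP}.

\begin{Theorem}\label{thm:refine}
For every $\varepsilon>0$, there are coordinates $\zeta$ such that
\[
D-\varepsilon\le\frac1{n+1}\sum_{j=1}^nc^{\zeta_j}(\varphi)\le c(\varphi).
\]
The second inequality holds for all coordinates.
\end{Theorem}

\begin{Remark}
The proof of Theorem \ref{thm:refine} does not use \eqref{eq:DP}, so it also gives another proof of that inequality.
\end{Remark}

\subsubsection{Characterization of the equality}
The next theorem answers Problem \ref{prob}.

\begin{Theorem}\label{thm:equal}
The following statements are equivalent:

$(1)$ $c(\varphi)=D$;

$(2)$ there are coordinates $\zeta$ such that $\varphi\le\max_{1\le j\le l}d_j\log|\zeta_j|+O(1)$ near $o$;

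$(3)$ there are coordinates $\zeta$ such that $\cJ(\lambda\varphi)=\cJ(\lambda\max_{1\le j\le l}d_j\log|\zeta_j|)$ for all $\lambda>0$.

When they hold, the same coordinates can be used in $(2)$ and $(3)$.
\end{Theorem}

\begin{Remark}
When $l=1$ and $d_1=e_1$, statement $(2)$ says that $\varphi-e_1\log|\zeta_1|$ is plurisubharmonic with Lelong number zero, and we recover \cite{GZ2}. When $d_1=\cdots=d_l$, Theorem \ref{thm:equal} describes the extremal germs studied in \cite{Ra}.
\end{Remark}

\subsubsection{Stability}
If $\varphi\le\Phi_{\zeta,w}+O(1)$, then $c(\varphi)\le|w|$. For germs that are almost extremal, this bound is almost attained, with $w$ close to $b$.

\begin{Theorem}\label{thm:stable}
For every $\varepsilon>0$, there are coordinates $\zeta$ and $w\in\Rp^n\setminus\{0\}$ such that $\varphi\le\Phi_{\zeta,w}+O(1)$ near $o$ and
\begin{align}
|w|-c(\varphi)&\le(n^2-1)\big(c(\varphi)-D\big)+\varepsilon,\label{eq:st1}\\
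\sum_{j=1}^n\big(\sqrt{w_j}-\sqrt{b_j}\big)^2&\le n^2\big(c(\varphi)-D\big)+\varepsilon.\label{eq:st2}
\end{align}
\end{Theorem}

\begin{Remark}\label{rem:sharp}
For $n\ge3$, the linear dependence on $c(\varphi)-D$ in \eqref{eq:st1} is optimal, and $n^2-1$ cannot be replaced by a constant smaller than $n-2$. We prove this in Section \ref{sec:stable}. We do not know the best constant.
\end{Remark}

\subsection{Applications}

\subsubsection{Ideals with minimal log canonical threshold}
We obtain Conjecture \ref{conj}, together with its analogue for ideals of any height.

\begin{Corollary}\label{cor:ideal}
Let $\fa\subset\fm$ be an ideal of height $l\ge1$, and let $d_k=e_k(\fa)/e_{k-1}(\fa)$. Then $c(\fa)=\sum_{k=1}^l1/d_k$ if and only if all $d_k$ are integers and
\[
\overline{\fa}=\overline{(\zeta_1^{d_1},\ldots,\zeta_l^{d_l})}
\]
for some coordinates $\zeta$, where the bar denotes integral closure.
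\end{Corollary}

\subsubsection{Monomial valuations}
Let $v:\cO\setminus\{0\}\to\Rp$ be a nontrivial valuation with finite log discrepancy $A(v)$ (see \cite{JM12}), and let $l$ be the height of the prime ideal $\{v>0\}$. Put $\fa_m:=\{v\ge m\}$ and
\[
e_k(v):=\lim_{m\to+\infty}\frac{e_k(\fa_m)}{m^k},\qquad D(v):=\sum_{k=1}^l\frac{e_{k-1}(v)}{e_k(v)}.
\]
We call $v$ monomial in the coordinates $\zeta$ if $v(F)$ is the minimum of $\sum\alpha_jv(\zeta_j)$ over the monomials $\zeta^\alpha$ that occur in $F$.

\begin{Corollary}\label{cor:val}
There are coordinates $\zeta$ such that
\[
0\le A(v)-\sum_{j=1}^nv(\zeta_j)\le(n+1)\big(A(v)-D(v)\big).
\]
Moreover, $A(v)=D(v)$ if and only if $v$ is monomial in some coordinates.
\end{Corollary}

\begin{Remark}
For $n=2$, the last assertion is the comparison of thinness and skewness of Favre--Jonsson \cite[Proposition 3.48]{FJ}. For arbitrary $n$, it gives the characterization proposed by Baily \cite[Conjecture 6.3]{Ba} in the case of the ring $\cO$.
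\end{Remark}

\section{Preparations I: Minimal $L^2$ integrals}

This section contains the extension results. The unit disc is denoted by $\Delta$, we write $z=(z',z_n)$, and all integrals are taken with respect to Lebesgue measure.

\subsection{Concavity on a fibration over the disc}
Let $\psi:=2\log|z_n|$ on $\Delta^n$, and let $u$ be plurisubharmonic on $\Delta^n$ and continuous on its closure. Let $\rho$ be a positive continuous function on $(0,+\infty)$ such that $\rho(t)e^{-t}$ is decreasing and integrable. Put $h(t):=\int_t^{+\infty}\rho(s)e^{-s}ds$. For a holomorphic function $f$ on $\Delta^{n-1}$ and $t\ge0$, the minimal $L^2$ integral is
\[
G(t):=\inf\left\{\int_{\{\psi<-t\}}|F|^2e^{-u}\rho(-\psi):F\in\cO(\{\psi<-t\}),\ F(\cdot,0)=f\right\}.
\]
We need the following special case of the concavity property, which originates in \cite{Gu}.

\begin{Theorem}[\cite{GMY}, see also \cite{BGMY}]\label{thm:concave}
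If $G(t)<+\infty$ for some $t$, then $G(h^{-1}(r))$ is concave on $(0,h(0)]$ and tends to $0$ as $r\to0$. In particular, $G(0)/h(0)\le G(t)/h(t)$ for all $t\ge0$.
\end{Theorem}

The next lemma is a case of the optimal extension theorems in \cite{GZ1,BGMY}. We include its short derivation.

\begin{Lemma}\label{lem:fibre}
Let $g$ be holomorphic near $\overline{\Delta}{}^n$ with $g(\cdot,0)\not\equiv0$. Let $s>0$ and $\gamma<1$. If $f\in\cO(\Delta^{n-1})$ satisfies $I:=\int_{\Delta^{n-1}}|f|^2|g(\cdot,0)|^{-2s}<+\infty$, then there is $F\in\cO(\Delta^n)$ with $F(\cdot,0)=f$ and
\[
\int_{\Delta^n}|F|^2|g|^{-2s}|z_n|^{-2\gamma}\le\frac{\pi I}{1-\gamma}.
\]
\end{Lemma}

\begin{proof}
Since $g$ is bounded, $f\in L^2(\Delta^{n-1})$. For $\delta\in(0,1)$, take $u=s\log(|g|^2+\delta)$ and $\rho(t)=e^{\gamma t}$. Then
\[
\rho(-\psi)=|z_n|^{-2\gamma},\qquad h(t)=\frac{e^{-(1-\gamma)t}}{1-\gamma},\qquad\int_{\{|z_n|^2<e^{-t}\}}|z_n|^{-2\gamma}=\pi h(t).
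\]
Testing $G(t)$ with the function $f(z')$ and using the uniform continuity of $u$, we get
\[
\limsup_{t\to+\infty}\frac{G(t)}{h(t)}\le\pi\int_{\Delta^{n-1}}|f|^2e^{-u(\cdot,0)}\le\pi I.
\]
By Theorem \ref{thm:concave}, there is $F_\delta\in\cO(\Delta^n)$ with $F_\delta(\cdot,0)=f$ and
\[
\int_{\Delta^n}|F_\delta|^2(|g|^2+\delta)^{-s}|z_n|^{-2\gamma}\le\frac{\pi I}{1-\gamma}+\delta.
\]
For an integer $k\ge\max\{0,-\gamma\}$, the functions $z_n^kF_\delta$ are bounded in $L^2(\Delta^n)$. By the maximum principle, the $F_\delta$ are locally uniformly bounded. Take a convergent subsequence as $\delta\to0$ and apply Fatou's lemma.
\end{proof}

\subsection{Optimal jets $L^2$ extension along a flag}
Order $\N^n$ lexicographically, comparing $\alpha_n$ first, then $\alpha_{n-1}$, and so on. For $F=\sum a_\alpha z^\alpha\ne0$, let $\ini(F)$ be the first $\alpha$ with $a_\alpha\ne0$, and call the corresponding $a_\alpha z^\alpha$ the initial term of $F$. Then $\ini(FG)=\ini(F)+\ini(G)$. Let
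\[
L_k:=\{z_{k+1}=\cdots=z_n=0\}.
\]
If $F|_{L_k}\ne0$, then $\ini(F)=(\ini(F|_{L_k}),0)$. For an ideal $I$, let $\ini(I)$ be the set of all $\ini(F)$ with $F\in I\setminus\{0\}$.

\begin{Proposition}\label{prop:flag}
Let $g\not\equiv0$ be holomorphic near $\overline{\Delta}{}^n$, with initial term $az^\beta$. Let $s>0$ and $\alpha\in\N^n$ satisfy $s\beta_j<\alpha_j+1$ for all $j$. Then there is $F\in\cO(\Delta^n)$ with initial term $z^\alpha$ such that
\[
\int_{\Delta^n}|F|^2|g|^{-2s}\le|a|^{-2s}\prod_{j=1}^n\frac{\pi}{\alpha_j+1-s\beta_j}.
\]
\end{Proposition}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. Write $g=z_n^{\beta_n}g_1$. The initial term of $g_1(\cdot,0)$ is $a(z')^{\beta'}$. The induction hypothesis, applied to $g_1(\cdot,0)$, gives $f\in\cO(\Delta^{n-1})$ with initial term $(z')^{\alpha'}$ and the corresponding estimate. Extend $f$ to $F_1$ by Lemma \ref{lem:fibre}, applied to $g_1$ and $\gamma=s\beta_n-\alpha_n<1$. Then $F:=z_n^{\alpha_n}F_1$ has the required properties.
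\end{proof}

The constant is optimal, as one sees by taking $g=az^\beta$.

\section{Preparations II: Multiplier ideals and jumping numbers}

Throughout this section, $\fb_m:=\cJ(m\varphi)$ for integers $m>c(\varphi)$. These ideals are nonzero and proper.

\subsection{Multiplier ideals and Lelong numbers}
We first recall some standard results.

\begin{Lemma}\label{lem:known}
$(1)$ {\rm(\cite{OT,D92})} Suppose that $\varphi$ is plurisubharmonic on $\Delta^n$, and let $p\in\Delta^n$ satisfy $\varphi(p)>-\infty$. Then there is $g\in\cO(\Delta^n)$ with $|g(p)|=e^{m\varphi(p)}$ and $\int_{\Delta^n}|g|^2e^{-2m\varphi}\le C_n$. Moreover, $m\varphi\le\log|\fb_m|+O(1)$ near $o$.

$(2)$ {\rm(\cite{DEL})} $\fb_{2m}\subset\fb_m^2$.

$(3)$ {\rm(Skoda's theorem, see \cite[\S9.6]{Laz})} For every ideal $\fa\neq0$ and every integer $m\ge n$, one has $\cJ(m\log|\fa|)\subset\fa^{m-n+1}$.

$(4)$ {\rm(see \cite{BGMY}, \cite[\S9.3]{Laz})} A germ belongs to $\cJ(\lambda\Phi_{\zeta,w})$ if and only if each of its monomials $\zeta^\alpha$ satisfies $w\cdot(\alpha+\one)>\lambda$. In particular, $c(\Phi_{\zeta,w})=|w|$.
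\end{Lemma}

\begin{Lemma}[cf. \cite{DK}]\label{lem:approx}
For every $F\in\cO\setminus\{0\}$,
\[
\frac1{m\,c^F(\fb_m)}\le\frac1{c^F(\varphi)}\le\frac1{m\,c^F(\fb_m)}+\frac1m.
\]
In particular, $m\,c^F(\fb_m)\to c^F(\varphi)$ as $m\to+\infty$.
\end{Lemma}

\begin{proof}
The first inequality follows from Lemma \ref{lem:known}(1). For the second, let $0<s<c^F(\fb_m)$ and $\lambda=ms/(1+s)$. Then
\[
|F|^2e^{-2\lambda\varphi}=\big(|F|^2|\fb_m|^2e^{-2m\varphi}\big)^{\frac s{1+s}}\big(|F|^2|\fb_m|^{-2s}\big)^{\frac1{1+s}}
\]
is integrable near $o$ by H\"older's inequality, and $1/\lambda=1/(ms)+1/m$.
\end{proof}

Let $\fa$ be an ideal of height at least $k$. For almost every $k$-plane $L$ through $o$, the ideal $\fa|_L$ has finite colength, and $e_k(\fa)$ equals the Hilbert--Samuel multiplicity $e(\fa|_L)$. This is Siu's slicing theorem \cite{Siu} combined with \cite{D09}.

\begin{Lemma}\label{lem:generic}
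After a unitary change of the coordinates $z$, the ideal $\fb_m|_{L_k}$ has finite colength and
\[
e(\fb_m|_{L_k})\le m^kd_1\cdots d_k
\]
for all $m$ and all $1\le k\le l$.
\end{Lemma}

\begin{proof}
The ideal $\fb_m$ has height at least $l$. In case (a) this holds because $\fb_m\neq0$. In case (b) it holds because the zero set of $\fb_m$ lies in the unbounded locus of $\varphi$. In case (c), the Lelong number of $\varphi$ is at least $1/m$ on this zero set \cite{Sk}, and such points are isolated \cite{Ce}.

Since $m\varphi\le\log|\fb_m|+O(1)$, the comparison theorem for Lelong numbers gives $e_k(\fb_m)\le m^ke_k(\varphi)$; see \cite[Chapter III, \S7]{Db}, and \cite[Lemma 4.1]{ACCP} for case (c). Now use \eqref{eq:hyp}. There are only countably many pairs $(m,k)$, so almost every unitary change of coordinates works.
\end{proof}

From now on, $z$ denotes coordinates as in Lemma \ref{lem:generic}, and initial exponents are taken with respect to $z$.

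\subsection{Initial exponents}
We call an $n$-tuple $\zeta=(\zeta_1,\ldots,\zeta_n)$ of germs \emph{adapted} if $\ini(\zeta_j)=\bu_j$ for all $j$.

\begin{Lemma}\label{lem:adapted}
An adapted $n$-tuple $\zeta$ is a system of coordinates. Every $F\ne0$ has the same initial exponent with respect to $\zeta$ and with respect to $z$.
\end{Lemma}

\begin{proof}
The expansion of $\zeta_j$ contains $z_j$, but it contains no constant term and no $z_i$ with $i<j$. Hence the Jacobian matrix at $o$ is triangular and invertible.

Next, $\zeta_n$ is $z_n$ times a unit. So the last entry $\alpha_n$ of the initial exponent is the vanishing order of $F$ along $L_{n-1}$ in both systems. The restrictions of $F/z_n^{\alpha_n}$ and $F/\zeta_n^{\alpha_n}$ to $L_{n-1}$ differ by a unit, and the restriction of $(\zeta_1,\ldots,\zeta_{n-1})$ to $L_{n-1}$ is adapted. We conclude by induction on $n$.
\end{proof}

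\begin{Lemma}\label{lem:nested}
If $I\subset J$ are ideals of $\cO$ with $\ini(I)=\ini(J)$, then $I=J$.
\end{Lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. For $k\ge0$, let
\[
I_k:=\{(F/z_n^k)|_{L_{n-1}}:F\in I\cap(z_n^k)\},
\]
and define $J_k$ likewise. Then $I_k\subset J_k$ and $\ini(I_k)=\{\alpha':(\alpha',k)\in\ini(I)\}=\ini(J_k)$. Hence $I_k=J_k$, which gives $J\cap(z_n^k)\subset I+J\cap(z_n^{k+1})$. It follows that $J\subset I+(z_n^k)$ for every $k$, and Krull's intersection theorem gives $J=I$.
\end{proof}

\subsection{An upper bound for jumping numbers}
For arbitrary coordinates $\zeta$, define $w(\zeta)=(w_1,\ldots,w_n)$ by
\begin{equation}\label{eq:w}
w_j:=n\,c(\varphi)-\sum_{i\ne j}c^{\zeta_i}(\varphi).
\end{equation}

\begin{Proposition}\label{prop:upper}
Let $w=w(\zeta)$. The following statements hold:

$(1)$ if the monomial $\zeta^\alpha$ occurs in $F$, then $c^F(\varphi)\le c(\varphi)+w\cdot\alpha$;

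$(2)$ $\sum_jc^{\zeta_j}(\varphi)\le(n+1)c(\varphi)$, and $w\in\Rp^n\setminus\{0\}$;

$(3)$ $\varphi\le\Phi_{\zeta,w}+O(1)$ near $o$.
\end{Proposition}

\begin{proof}
(1) By Lemma \ref{lem:approx}, it suffices to treat $\varphi=\log|\fa|$ for a nonzero proper ideal $\fa$. Let $\pi$ be a log resolution of $\fa$ over a neighbourhood of $o$. Near each point of $\pi^{-1}(o)$, there are local coordinates $y$ in which $\pi^*\fa$ and the Jacobian $J$ of $\zeta\circ\pi$ are monomial up to units. By the change of variables formula, there are such a point and a coordinate hyperplane $E$ through it with
\[
c(\fa)=\frac{1+\ord_EJ}{N},\qquad N:=\ord_E\pi^*\fa>0.
\]
Put $v(G):=\ord_E(G\circ\pi)/N$ for $G\in\cO\setminus\{0\}$. Testing integrability at a general point of $E$, we find
\begin{equation}\label{eq:v1}
c^G(\fa)\le c(\fa)+v(G).
\end{equation}

Let $\partial_j=\partial/\partial\zeta_j$, and suppose that $\partial_jG\ne0$. The form
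\[
\pi^*\Big(\frac{dG}G\wedge\bigwedge_{i\ne j}\frac{d\zeta_i}{\zeta_i}\Big)=\pm\,\pi^*\Big(\frac{\partial_jG}{G\prod_{i\ne j}\zeta_i}\Big)J\,dy_1\wedge\cdots\wedge dy_n
\]
is a product of logarithmic differentials, so it has at most a simple pole along $E$. Together with \eqref{eq:v1} for the functions $\zeta_i$, this gives
\[
v(\partial_jG)\ge v(G)+\sum_{i\ne j}v(\zeta_i)-c(\fa)\ge v(G)-w_j.
\]
The germ $\partial^\alpha F$ is a unit. Iterating the last inequality, we get $0=v(\partial^\alpha F)\ge v(F)-w\cdot\alpha$. Now (1) follows from \eqref{eq:v1}.

(2) Taking $F=\zeta_j$ in (1) gives $w_j\ge c^{\zeta_j}(\varphi)-c(\varphi)\ge0$. The first of these inequalities is the asserted bound for the sum. If $w=0$, then (1) would give $c^F(\varphi)\le c(\varphi)$ for all $F\ne0$, which fails for $F\in\fb_m$.

(3) We may rescale $\zeta$ and subtract a constant, so that $\varphi$ is negative and plurisubharmonic on the unit polydisc in the coordinates $\zeta$. Let $p$ satisfy $|p_j|<1/2$ for all $j$ and $\varphi(p)>-\infty$. Take $g=\sum g_\alpha\zeta^\alpha$ as in Lemma \ref{lem:known}(1). Its unweighted $L^2$ norm is bounded, so $|g_\alpha|\le C\prod_j(\alpha_j+1)^{1/2}$, with $C$ independent of $m$ and $p$.

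Since $c^g(\varphi)\ge m$, statement (1) shows that $w\cdot\alpha\ge m-c(\varphi)$ whenever $g_\alpha\ne0$. For such $\alpha$,
\[
|p^\alpha|=2^{-|\alpha|}|(2p)^\alpha|\le2^{-|\alpha|}e^{(m-c(\varphi))\Phi_{\zeta,w}(2p)}.
\]
Summing over $\alpha$, we obtain $e^{m\varphi(p)}\le C'e^{(m-c(\varphi))\Phi_{\zeta,w}(2p)}$, with $C'$ independent of $m$ and $p$. Letting $m\to+\infty$ gives $\varphi(p)\le\Phi_{\zeta,w}(2p)$, which proves (3).
\end{proof}

\section{Preparations III: A concave function}

In this section, we turn Proposition \ref{prop:flag} into a lower bound for the numbers
\[
\tau(\alpha):=\sup\{c^F(\varphi):\ini(F)=\alpha\},\qquad\alpha\in\N^n.
\]
Note that $\tau(0)=c(\varphi)$, because $\ini(F)=0$ exactly when $F$ is a unit.

\subsection{Construction of the function}
For a nonzero proper ideal $\fa$ and $x\in\Rp^n$, let
\[
\theta_\fa(x):=\sup\big\{p/q:\ \ini(g)\le qx\text{ for some }g\in\fa^p\setminus\{0\}\big\},
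\]
where $p\ge0$ and $q\ge1$ are integers. We have $0\le\theta_\fa(x)\le|x|$, since $p\le\ord_og\le|\ini(g)|$. The function $\theta_\fa$ is nondecreasing in each variable.

If $(p,q,g)$ is admissible for $x$ and $(p',q',g')$ is admissible for $x'$, then $(pq'+p'q,\,qq',\,g^{q'}(g')^q)$ is admissible for $x+x'$. Thus $\theta_\fa$ is superadditive. It follows from this and the definition that $\theta_\fa(tx)=t\theta_\fa(x)$ for positive integers $t$. The same then holds for positive rational $t$, and by monotonicity for all $t>0$. In particular, $\theta_\fa$ is concave.

\begin{Lemma}\label{lem:theta}
$(1)$ If $0<\lambda<\theta_\fa(\alpha+\one)$, then there is $F\in\cO$ with $\ini(F)=\alpha$ and $c^F(\fa)\ge\lambda$.

$(2)$ If $\fa|_{L_k}$ has finite colength, then $\int_{\Rp^k}e^{-\theta_\fa(x,0)}dx\le e(\fa|_{L_k})$.
\end{Lemma}

\begin{proof}
(1) Choose $g\in\fa^p$ with $\beta:=\ini(g)\le q(\alpha+\one)$ and $p/q>\lambda$. Then $s:=\lambda/p$ satisfies $s\beta_j<\alpha_j+1$ for all $j$. After a dilation, Proposition \ref{prop:flag} gives $F$ with $\ini(F)=\alpha$ such that $|F|^2|g|^{-2s}$ is integrable near $o$. Since $|g|\le C|\fa|^p$, the function $|F|^2|\fa|^{-2\lambda}$ is integrable too.

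(2) Let $P:=\{x\in\Rp^k:\theta_\fa(x,0)<1\}$, and let $\Gamma_p:=\N^k\setminus\ini(\fa^p|_{L_k})$. The monomials with exponents in $\Gamma_p$ are linearly independent modulo $\fa^p|_{L_k}$. Hence $\#\Gamma_p$ is at most the colength of that ideal.

If $x\in P$, then the componentwise integer part $\lfloor px\rfloor$ lies in $\Gamma_p$. Otherwise some $g\in\fa^p$ would satisfy $\ini(g)=(\lfloor px\rfloor,0)\le p(x,0)$, and so $\theta_\fa(x,0)\ge1$. Therefore $p^k\vol(P)\le\#\Gamma_p$. Letting $p\to+\infty$ gives $k!\vol(P)\le e(\fa|_{L_k})$. By homogeneity, the integral in (2) equals $k!\vol(P)$.
\end{proof}

By Lemma \ref{lem:known}(2), we have $2m\theta_{\fb_{2m}}\le m\theta_{\fb_m}$. So the decreasing limit
\[
\Theta:=\lim_{i\to+\infty}2^i\theta_{\fb_{2^i}}
\]
exists. It is nonnegative, nondecreasing, superadditive and homogeneous of degree one on $\Rp^n$, and $\Theta(x)\le C|x|$.

\begin{Proposition}\label{prop:Theta}
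For $1\le k\le l$,
\begin{equation}\label{eq:covol}
\int_{\Rp^k}e^{-\Theta(x,0)}dx\le d_1\cdots d_k.
\end{equation}
For every $\alpha\in\N^n$ and every adapted $\zeta$,
\begin{equation}\label{eq:sandwich}
\Theta(\alpha+\one)\le\tau(\alpha)\le c(\varphi)+w(\zeta)\cdot\alpha.
\end{equation}
\end{Proposition}

\begin{proof}
Lemma \ref{lem:theta}(2) and Lemma \ref{lem:generic} give \eqref{eq:covol} with $m\theta_{\fb_m}$ in place of $\Theta$. Pass to the limit by monotone convergence.

Let $0<\lambda<\Theta(\alpha+\one)$, and let $m=2^i$ be large. Then $\theta_{\fb_m}(\alpha+\one)>\lambda/m$. By Lemma \ref{lem:theta}(1) and Lemma \ref{lem:approx}, there is $F$ with $\ini(F)=\alpha$ and $1/c^F(\varphi)\le1/\lambda+1/m$. This proves the first inequality in \eqref{eq:sandwich}.

If $\ini(F)=\alpha$, then $\zeta^\alpha$ occurs in $F$ by Lemma \ref{lem:adapted}. So the second inequality follows from Proposition \ref{prop:upper}(1).
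\end{proof}

\subsection{The concavity degenerating to linearity}

\begin{Lemma}\label{lem:convex}
The following statements hold:

$(1)$ $\displaystyle D\le\frac1{n+1}\sum_{j=1}^n\Theta(\one+\bu_j)\le\Theta(\one)$;

$(2)$ if $w\in\Rp^n$ and $\Theta(x)\le w\cdot x$ on $\Rp^n$, then $\sum_j(\sqrt{w_j}-\sqrt{b_j})^2\le|w|-D$;

$(3)$ if $\Theta(\one)=D$, then $\Theta(x)=b\cdot x$ for all $x\in(0,+\infty)^n$.
\end{Lemma}

\begin{proof}
Let $\mu$ be the probability measure $e^{-|y|}dy$ on $\Rp^n$, and put $S:=\int\Theta\,d\mu$. We set $b_{n+1}:=0$, so that $b_{l+1}=0$ in all cases.

(1) For $k\le l$, let $y^{(k)}:=(d_1y_1,\ldots,d_ky_k,0,\ldots,0)$. After a linear change of variables, \eqref{eq:covol} reads
\[
\int e^{y_1+\cdots+y_k-\Theta(y^{(k)})}d\mu(y)\le1.
\]
By Jensen's inequality, $\int\Theta(y^{(k)})d\mu\ge k$. The numbers $b_k-b_{k+1}$ are nonnegative, and
\[
\sum_{k=1}^l(b_k-b_{k+1})y^{(k)}=(y_1,\ldots,y_l,0,\ldots,0)\le y.
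\]
Since $\Theta$ is nondecreasing, superadditive and homogeneous, we obtain
\begin{equation}\label{eq:S}
S\ge\sum_{k=1}^lk(b_k-b_{k+1})=D.
\end{equation}

The measure $y_j\,d\mu$ is a probability measure with barycentre $\one+\bu_j$. By concavity, $\Theta(\one+\bu_j)\ge\int y_j\Theta\,d\mu$. Integrating along rays and using the homogeneity of $\Theta$, we find $\int|y|\Theta\,d\mu=(n+1)S$. Hence
\[
(n+1)D\le(n+1)S\le\sum_{j=1}^n\Theta(\one+\bu_j)\le\Theta\big((n+1)\one\big)=(n+1)\Theta(\one).
\]

(2) By \eqref{eq:covol}, we have $w_1\cdots w_k\ge b_1\cdots b_k>0$ for $k\le l$. Summation by parts gives
\[
\sum_{j=1}^lb_j\log\frac{w_j}{b_j}=\sum_{k=1}^l(b_k-b_{k+1})\log\frac{w_1\cdots w_k}{b_1\cdots b_k}\ge0.
\]
The quantity $w_j-b_j-(\sqrt{w_j}-\sqrt{b_j})^2$ vanishes for $j>l$. For $j\le l$ it equals $2b_j(\sqrt{w_j/b_j}-1)$, which is at least $b_j\log(w_j/b_j)$. Summing over $j$ proves (2).

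(3) As $\Theta$ is concave, homogeneous and nonnegative, there is $w\in\Rp^n$ with $\Theta(x)\le w\cdot x$ on $\Rp^n$ and $|w|=\Theta(\one)=D$. By (2), $w=b$. By \eqref{eq:S},
\[
\int\big(b\cdot y-\Theta(y)\big)d\mu=D-S\le0.
\]
The integrand is nonnegative, and it is continuous on $(0,+\infty)^n$. Hence it vanishes there.
\end{proof}

\section{Proofs of Theorem \ref{thm:refine}, Theorem \ref{thm:equal} and Theorem \ref{thm:stable}}

In this section, we write $c:=c(\varphi)$.

\subsection{Proof of Theorem \ref{thm:refine}}

\begin{proof}
By \eqref{eq:sandwich}, we can choose $\zeta_j\in\cO$ with
\[
\ini(\zeta_j)=\bu_j,\qquad c^{\zeta_j}(\varphi)\ge\Theta(\one+\bu_j)-\varepsilon.
\]
By Lemma \ref{lem:adapted}, $\zeta$ is a system of coordinates. Lemma \ref{lem:convex}(1) gives $\sum_jc^{\zeta_j}(\varphi)\ge(n+1)(D-\varepsilon)$. The second inequality is Proposition \ref{prop:upper}(2).
\end{proof}

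Note that the coordinates obtained in this proof are adapted.

\subsection{Proof of Theorem \ref{thm:equal}}

\begin{proof}
The function in statements (2) and (3) is $\Phi_{\zeta,b}$, whose threshold is $D$. Hence (3) implies (1). Statement (2) gives $c\le D$, so it implies (1) by Theorem \ref{thm:refine}.

Now assume that $c=D$. We prove (2) and (3) in three steps.

\emph{Step 1. We show that $\tau(\alpha)=c+b\cdot\alpha$ for all $\alpha\in\N^n$.}

By Lemma \ref{lem:convex}(1) and \eqref{eq:sandwich}, $D\le\Theta(\one)\le\tau(0)=c=D$. So Lemma \ref{lem:convex}(3) applies, and
\[
\tau(\alpha)\ge\Theta(\alpha+\one)=c+b\cdot\alpha.
\]
In particular, for every $\delta>0$ there is an adapted $\zeta$ with $c^{\zeta_j}(\varphi)\ge c+b_j-\delta$ for all $j$. By \eqref{eq:w} and $|b|=c$, we have $w(\zeta)\le b+(n-1)\delta\one$. Then \eqref{eq:sandwich} gives
\[
\tau(\alpha)\le c+b\cdot\alpha+(n-1)\delta|\alpha|.
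\]
Let $\delta\to0$.

\emph{Step 2. We show that the suprema $\tau(\bu_j)$ are attained.}

Let $\Sigma:=\{c+b\cdot\alpha:\alpha\in\N^n\}$, which is a closed discrete subset of $\mathbb{R}$. Let $S_\lambda:=\{\alpha:c+b\cdot\alpha>\lambda\}$. By Step 1,
\begin{equation}\label{eq:Slambda}
S_\lambda\subset\ini\big(\cJ(\lambda\varphi)\big)\subset\{\alpha:c+b\cdot\alpha\ge\lambda\}\qquad(\lambda>0).
\end{equation}
Fix $j$, and choose $0<\lambda_j<c+b_j$ such that $[\lambda_j,c+b_j)$ does not meet $\Sigma$. For $\lambda$ in this interval, \eqref{eq:Slambda} gives $\ini(\cJ(\lambda\varphi))=S_{\lambda_j}$. By Lemma \ref{lem:nested}, the ideal $\cJ(\lambda\varphi)$ is constant on the interval.

Since $\bu_j\in S_{\lambda_j}$, this ideal contains a germ $\zeta_j$ with $\ini(\zeta_j)=\bu_j$. Thus $c^{\zeta_j}(\varphi)\ge c+b_j$, and equality holds by Step 1.

\emph{Step 3. Conclusion.}

The germs $\zeta_j$ of Step 2 form adapted coordinates, and $w(\zeta)=b$ by \eqref{eq:w}. Proposition \ref{prop:upper}(3) gives $\varphi\le\Phi_{\zeta,b}+O(1)$, which is statement (2).

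Consequently $\cJ(\lambda\varphi)\subset\cJ(\lambda\Phi_{\zeta,b})$ for all $\lambda>0$. By \eqref{eq:Slambda}, Lemma \ref{lem:known}(4) and Lemma \ref{lem:adapted},
\[
S_\lambda\subset\ini\big(\cJ(\lambda\varphi)\big)\subset\ini\big(\cJ(\lambda\Phi_{\zeta,b})\big)\subset S_\lambda.
\]
By Lemma \ref{lem:nested}, the two ideals are equal. This is statement (3).
\end{proof}

\subsection{Proofs of Theorem \ref{thm:stable} and Remark \ref{rem:sharp}}\label{sec:stable}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $\delta=\varepsilon/n^2$. As in the proof of Theorem \ref{thm:refine}, take adapted coordinates $\zeta$ with $\sum_jc^{\zeta_j}(\varphi)\ge(n+1)(D-\delta)$, and let $w=w(\zeta)$. By Proposition \ref{prop:upper}, $w\in\Rp^n\setminus\{0\}$ and $\varphi\le\Phi_{\zeta,w}+O(1)$. Moreover,
\[
|w|=n^2c-(n-1)\sum_{j=1}^nc^{\zeta_j}(\varphi)\le c+(n^2-1)(c-D)+\varepsilon,
\]
which is \eqref{eq:st1}.

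For $x\in\Rp^n$ and $t>0$, monotonicity and \eqref{eq:sandwich} give
\[
t\Theta(x)\le\Theta(\lfloor tx\rfloor+\one)\le c+t\,w\cdot x.
\]
Letting $t\to+\infty$, we get $\Theta(x)\le w\cdot x$. By Lemma \ref{lem:convex}(2), the left-hand side of \eqref{eq:st2} is at most $|w|-D\le n^2(c-D)+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:sharp}]
Let $Q=z_1^2+\cdots+z_n^2$. For a positive integer $a$, put
\[
\fa:=(Q^a)+\fm^{2a+1},\qquad\varphi:=\frac{\log|\fa|}{2a+1}.
\]
On a general $k$-plane, $\fa$ has the integral closure of $(Q^a,\ell_2^{2a+1},\ldots,\ell_k^{2a+1})$, where the $\ell_i$ are general linear forms. Hence $e_k(\varphi)=2a/(2a+1)$ for $1\le k\le n$. With $l=n$ and $d_k=e_k/e_{k-1}$, we get $D=n+\frac1{2a}$.

The set $\{|z|<r,\ |Q|<r^{2+1/a}\}$ has volume at least $Cr^{2n+2/a}$ for small $r$, and $\varphi\le\log r+O(1)$ on it. So $c\le n+1/a$, and $c-D\le\frac1{2a}$.

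Suppose that $\varphi\le\Phi_{\zeta,w}+O(1)$. By Cauchy's estimates, every monomial $\zeta^\alpha$ of $Q$ satisfies $w\cdot\alpha\ge2+1/a$. The Hessian of $Q$ at $o$ is nondegenerate in all coordinates, so there is a permutation $\sigma$ such that each $\zeta_j\zeta_{\sigma(j)}$ occurs in $Q$. Summing over $j$, we get $|w|\ge n+\frac n{2a}$. Therefore
\[
|w|-c\ge\frac{n-2}{2a}\ge(n-2)(c-D),
\]
while $c-D\to0$ as $a\to+\infty$.
\end{proof}

\section{Proofs of Corollary \ref{cor:ideal} and Corollary \ref{cor:val}}

\subsection{Proof of Corollary \ref{cor:ideal}}

\begin{proof}
The threshold depends only on the integral closure, so the sufficiency follows from Lemma \ref{lem:known}(4).

For the necessity, take the coordinates $\zeta$ given by Theorem \ref{thm:equal} for $\varphi=\log|\fa|$. Then $\log|\fa|\le\Phi_{\zeta,b}+O(1)$. For $j\le l$ and $m\ge n$, Lemma \ref{lem:known}(3) and (4) give
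\[
\zeta_j^{\lceil md_j\rceil}\in\cJ(m\Phi_{\zeta,b})=\cJ(m\log|\fa|)\subset\fa^{m-n+1}.
\]
Pull both relations back by a holomorphic arc $\gamma:(\C,0)\to(\C^n,o)$ and let $m\to+\infty$. We obtain
\[
\ord_0\gamma^*\fa=\min_{1\le j\le l}d_j\ord_0\gamma^*\zeta_j.
\]
Taking for $\gamma$ the $\zeta_j$-axis shows that $d_j$ is an integer. Thus $\fa$ and $(\zeta_1^{d_1},\ldots,\zeta_l^{d_l})$ have the same order along every arc. By the curve criterion (see \cite[\S9.6]{Laz}), they have the same integral closure.
\end{proof}

\subsection{Proof of Corollary \ref{cor:val}}

\begin{proof}
We use two facts from \cite[\S5 and \S6]{JM12}; see \cite{JM14} for the analytic setting. First, for every nonzero proper ideal $\fa$ and every $F\ne0$,
\begin{equation}\label{eq:JM}
c^F(\fa)\,v(\fa)\le A(v)+v(F).
\end{equation}
Second, $\sum_jv(\zeta_j)\le A(v)$ for all coordinates $\zeta$, with equality if and only if $v$ is monomial in $\zeta$.

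Let $\mathfrak p=\{v>0\}$. Each $\fa_m$ has radical $\mathfrak p$, hence height $l$. The limits $e_k(v)$ exist, because $e_k(\fa_m)^{1/k}$ is subadditive in $m$ by the Minkowski inequality for multiplicities. They are positive. Indeed, \eqref{eq:JM} for principal ideals and Skoda's bound $c\ge1/e_1$ give $v(F)\le A(v)\ord_oF$, so $e_k(\fa_m)\ge(m/A(v))^k$.

Apply Theorem \ref{thm:refine} to $\frac1m\log|\fa_m|$, with $d_k$ the ratios of its consecutive Lelong numbers. By \eqref{eq:JM}, its jumping number at $\zeta_j$ is at most $A(v)+v(\zeta_j)$. Letting $m\to+\infty$, we obtain
\[
nA(v)+\sup_\zeta\sum_{j=1}^nv(\zeta_j)\ge(n+1)D(v).
\]
The ring $\cO_{\mathfrak p}/\mathfrak p^N\cO_{\mathfrak p}$ has finite length for every $N$. So $v$ takes only finitely many values in $[0,A(v)]$ on $\cO$, and the supremum is attained. This proves the asserted inequalities.

If $A(v)=D(v)$, then $\sum_jv(\zeta_j)=A(v)$ for these coordinates, so $v$ is monomial. Conversely, if $v$ is monomial with positive weights $w_1\ge\cdots\ge w_l$, then $e_k(v)=(w_1\cdots w_k)^{-1}$. Hence $D(v)=w_1+\cdots+w_l=A(v)$.
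\end{proof}

\end{document}
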